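# Large-data global well-posedness of the intermediate NLS at critical regularity, with and without a background

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing intermediate nonlinear Schrödinger equation with nonvanishing conditions at infinity is globally well-posed for arbitrary $L^2$ perturbations of finite-energy data. This regularity is scaling-critical; earlier results required two derivatives. On zero background we obtain large-data global well-posedness in $L^2(\mathbb R)$ and prove an equicontinuity conjecture of Chapouto, Forlano and Laurens. For the generalized, non-integrable equation we prove unconditional global well-posedness in the energy space whenever $\beta>-|\alpha|$.

## 1. Introduction

Consider
$$iu_t-u_{xx}=u(i\alpha-\beta T_\delta)\partial_x|u|^2,\qquad (t,x)\in\mathbb R^2, \tag{1.1}$$
where $\alpha,\beta\in\mathbb R$ and $0<\delta\le\infty$. The operator $T_\delta$ has symbol $-i\coth(\delta\xi)$, and $T_\infty=H$ is the Hilbert transform. The case $\alpha=\beta=1$ is Pelinovsky's intermediate NLS (INLS). For $\delta=\infty$ it is the defocusing Calogero–Moser derivative NLS.

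Fix $\rho\ge0$ and put $n_u=|u|^2-\rho^2$. Throughout, a prime denotes $\partial_x$, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. For integers $k\geq1$ let
$$\mathcal Z^k_\rho=\{u\in L^\infty: u'\in H^{k-1},\ n_u\in L^2\},\qquad \mathcal Z^\infty_\rho=\bigcap_k\mathcal Z^k_\rho .$$
The energy space $\mathcal Z_\rho^1$ carries the metric and size functional
$$d^1(u,v)=\|u-v\|_\infty+\|u'-v'\|+\|n_u-n_v\|,\qquad \mathcal M(u)=\|u\|_\infty+\|u'\|+\|n_u\|.$$
Let $S_M$ be the usual smooth frequency cutoff, equal to $1$ for $|\xi|\le M$ and to $0$ for $|\xi|\ge2M$. For $0\le s<1$ define
$$\mathcal Z^s_\rho=\mathcal Z^1_\rho+H^s,\qquad d^s(u,v)=d^1(S_1u,S_1v)+\|(1-S_1)(u-v)\|_{H^s}.$$
Addition $\mathcal Z_\rho^1\times H^1\to\mathcal Z_\rho^1$ and the map $1-S_M:\mathcal Z_\rho^1\to H^1$ are continuous. Hence a sequence converges in $\mathcal Z_\rho^s$ exactly when it is the sum of a sequence converging in $\mathcal Z^1_\rho$ and one converging in $H^s$. The space $\mathcal Z_\rho^s$ is complete, and $\mathcal Z_\rho^\infty$ is dense in it.

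### Previous results

*Nonzero background.* Akahori, Badreddine, Ibrahim and Kishimoto [1] proved local well-posedness of (1.1) in $\mathcal Z^2_\rho$. They proved global well-posedness there when $\alpha\ne0$, $\beta\ge0$ and $\rho>0$. Chen [5] and Sun [15] studied the defocusing and focusing Calogero–Moser cases, also with at least two derivatives. I know of no result at lower regularity.

*Zero background.* Killip, Laurens and Vişan [11] proved global well-posedness of the defocusing Calogero–Moser equation in the Hardy space $L^2_+$. For INLS, Hadama [10] proved global well-posedness for small data in $L^2$. Chapouto, Forlano and Laurens [4] proved local well-posedness in $H^s$ for $s>0$, and global well-posedness for small mass. They conjectured that in the defocusing case every bounded $L^2$-equicontinuous set of smooth data stays equicontinuous on bounded time intervals ($M^*=\infty$ in their notation).

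### New results

**Theorem A.** *Let $\alpha=\beta=1$, $0<\delta\le\infty$ and $0\le s<1$. Let $\mathcal X^s=\mathcal Z^s_\rho$ if $\rho>0$, and $\mathcal X^s=H^s(\mathbb R)$ if $\rho=0$. Then (1.1) is globally well-posed in $\mathcal X^s$, with no size restriction. Precisely, for every $T>0$ the solution map on smooth data ($\mathcal Z^\infty_\rho$, respectively $H^\infty$) extends uniquely to a continuous map*
$$\mathcal X^s\to C([-T,T];\mathcal X^s).$$

**Theorem B.** *Let $\alpha,\beta\in\mathbb R$, $0<\delta\le\infty$ and $\rho\ge0$. Every $u_0\in\mathcal Z^1_\rho$ has a distributional solution in $C([-T,T];\mathcal Z^1_\rho)$, where $T>0$ depends only on the parameters and a bound for $\mathcal M(u_0)$. The solution is unique in this class, depends continuously on $u_0$, and retains any $\mathcal Z^k_\rho$ regularity of $u_0$. If $\beta>-|\alpha|$, it is global.*

The scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$ preserves the family (1.1) and the $L^2$ norm, so $s=0$ is critical. Theorem A thus lowers the regularity in [1] from $s=2$ to the critical index. It also removes the smallness assumption of [4, 10] for the defocusing INLS. Corollary 4 proves the conjecture of [4]. As in [11], the rough solutions in Theorem A are the unique limits of smooth ones; unconditional uniqueness is claimed only in Theorem B.

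Theorem B lowers the regularity for the whole family. It also adds the cases $\rho=0$, $\alpha=0<\beta$ and $-|\alpha|<\beta<0$ to the global theorem of [1]. The strict inequality cannot be dropped in general: solutions can blow up when $\beta=-|\alpha|\ne0$, $\delta=\infty$, $\rho=0$ [12].

**Sources of ideas.** The gauge transforms follow Tao [16], de Moura–Pilod [13] and [3]. The Lax pair comes from Gérard–Lenzmann [9] and [3], and its renormalization on a background from Chen [5]. Treating finite depth as a perturbation of the deep-water Lax pair was suggested in [3]. The linear motion of the position operator underlies the projection method [14] and the explicit formulas of [8, 11]. The final Baire argument follows [6]. The main new steps are Lemma 2 and the convergence argument of Section 5.

## 2. Energy identities

Let $D=-i\partial_x$. Let $\Pi=\Pi_+$ and $\Pi_-$ project onto positive and negative frequencies, and write $h_\pm=\Pi_\pm h$. We have $T_\delta\partial_x=|D|+R$, where $R$ has symbol
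$$e^{-\delta|\xi|}\,\xi/\sinh(\delta\xi), \tag{2.1}$$
and $R=0$ if $\delta=\infty$. Each $\partial_x^kR$ has symbol in $H^1\cap L^1$, hence kernel in $L^1\cap L^\infty$. With $n=n_u$, equation (1.1) reads
$$u_t=-iu''+u(\alpha+\beta\operatorname{sgn}D)n'+i\beta(Rn)u. \tag{2.2}$$
By the symmetry $u\mapsto\bar u(-t,-x)$, it suffices to treat positive times.

For $v\in\mathcal Z^1_\rho$, $n=n_v$ and $a\in\mathbb R$, set
$$q_a=v'+\tfrac{ia}2nv,\qquad \ell(v)=Dv+v\Pi n,\qquad Q=\tfrac13\int(|v|^2+2\rho^2)n^2 .$$
Both $\|nv\|^2$ and $\|n\|_3^3+\rho^2\|n\|^2$ are at most $3Q$. Since $\int(n+iHn)^3=0$, we also have $Q=\|vHn\|^2$. Expanding the square gives, for real $\lambda$,
$$\|q_a+\tfrac\lambda2vHn\|^2=\|q_a\|^2-\tfrac\lambda2\langle|D|n,n\rangle+\tfrac{\lambda^2}4Q. \tag{2.3}$$
Since $\ell(v)=-i(q_1-\frac12vHn)$, it follows that
$$\|\ell(v)\|^2=\|q_1\|^2+\tfrac12\||D|^{1/2}n\|^2+\tfrac1{12}\|nv\|^2+\tfrac{\rho^2}6\|n\|^2. \tag{2.4}$$

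**Lemma 1.** (a) *If $N\ge N_0:=1+\rho^2$ and $\|\ell(v)\|\le N$, then, with absolute constants,*
$$\|v'\|+\rho\|n_v\|+\|n_v\|_3^{3/2}+\|v\|_\infty^2+\|\Pi n_v\|_\infty\lesssim N.$$
(b) *If $\mathcal M(v_j)$ is bounded and $v_j\to v$ locally uniformly, then $\ell(v_j)\rightharpoonup\ell(v)$ in $L^2$ and*
$$\rho\limsup\|n_{v_j}-n_v\|\le\sqrt6\,\limsup\|\ell(v_j)-\ell(v)\|.$$

*Proof.* (a) The first three terms are controlled by (2.4). Next, $\|n\|_\infty^2\le4\|nv\|\|v'\|\lesssim N^2$. This bounds $\|v\|_\infty^2$ and gives $\|n'\|\lesssim N^{3/2}$. Finally, $\|\Pi n\|_\infty\lesssim\|n\|_3^{3/5}\|n'\|^{2/5}\lesssim N$.

(b) Each of the five functions in (2.4) converges weakly in $L^2$ to its value at $v$. Hence (2.4) holds for the five differences, up to $o(1)$. ∎

## 3. Proof of Theorem B

We use three known facts.

**(F1)** [1, Theorem 1.1, Corollary 1.2, Theorem 4.1(i)]. Data in $\mathcal Z^k_\rho$, $k\ge2$, have solutions in $C([0,T];\mathcal Z^k_\rho)$, with $T$ bounded below in terms of $\mathcal M(u_0)+\|u_0''\|$. They conserve $E+\frac\beta2\langle Rn,n\rangle$, which is the quantity $\mathcal H_1$ of [1]. Here
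$$E=\|q_\alpha\|^2+\tfrac\beta2\langle|D|n,n\rangle+\tfrac{\alpha^2}4Q .$$

**(F2)** The Calderón commutator estimates [2, 7]:
$$\|[|D|,A]\psi\|\lesssim\|A'\|_\infty\|\psi\|,\qquad \|[|D|,A]\psi\|_1\lesssim\|A'\|\,\|\psi\|.$$

**(F3)** The Strichartz estimate: if $Z_t+iZ''-cZ'=\mathcal F$ with $c\in\mathbb R$, then
$$\|Z\|_{L^\infty_tL^2_x}\lesssim\|Z(0)\|+\|\mathcal F\|_{L^{4/3}_tL^1_x+L^1_tL^2_x}.$$

### Gauge transforms

Let $u\in C([0,T];\mathcal Z_\rho^1)$ solve (2.2). Then $y=u-u(0)$ lies in $CH^1\cap C^1H^{-1}$, which justifies the product rules below. We have
$$n_t=J',\qquad J=2\operatorname{Im}(\bar uu')+\alpha(n^2+2\rho^2n). \tag{3.1}$$
Put $G=\int_0^tJ\,d\tau$ and $F=\int_0^xn(0,\cdot)+G$, so that $F'=n$ and $F_t=J$. Using $i\operatorname{Im}(\bar uu')=\bar uu'-n'/2$, one finds that $z=e^{iaF/2}u$ solves
$$z_t+iz''-a\rho^2z'=z(\alpha-a+\beta\operatorname{sgn}D)n'+iV_az,$$
where $V_a=(\frac{a\alpha}2-\frac{a^2}4)(n^2+2\rho^2n)+\beta Rn$.

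Take $a=\alpha\pm\beta$ and $A_\pm=e^{iaF/2}$, so that $z'=A_\pm q_a$. Then $Z_\pm=\Pi_\pm z'$ solves
$$(\partial_t+i\partial_x^2-a\rho^2\partial_x)Z_\pm=\mp2\beta\,\partial_x\Pi_\pm(z\Pi_\mp n')+i\Pi_\pm\big[A_\pm(V_a'u+V_aq_a)\big]. \tag{3.2}$$
Since $\partial_x\Pi_\pm(z\Pi_\mp\psi)=[\partial_x\Pi_\pm,z]\Pi_\mp\psi$, (F2) gives
$$\|\partial_x\Pi_\pm(z\Pi_\mp\psi)\|_1\lesssim\|z'\|\|\psi\|. \tag{3.3}$$
Also $[\Pi_\pm,A]\partial_x=[\Pi_\pm\partial_x,A]-\Pi_\pm A'$. Hence (F2) and $|A_\pm|=1$ give, for $\psi\in L^2$,
$$\|\psi\|\le\sum_\pm\|\Pi_\pm(A_\pm\psi)\|+C(1+\|n\|_\infty)\|\psi\|_{H^{-1}}. \tag{3.4}$$

### A local bound

Suppose $\mathcal M(u(0))\le K_0$ and $\mathcal M(u)\le K$ on $[0,T]$, with $T\le1$. Duhamel's formula and $\|(e^{-it\partial_x^2}-1)\phi\|\lesssim t^{1/2}\|\phi'\|$ give $\|y\|\lesssim_KT^{1/2}$, hence $\|y\|_\infty\lesssim_KT^{1/4}$. Together with (3.2), (3.3) and (F3), this yields
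$$\|u\|_\infty+\|n\|+\|u'\|_{H^{-1}}+\|Z_\pm\|\le C(K_0)+C(K)T^{1/4}.$$
By (3.4) with $\psi=u'$, we get $\mathcal M(u)\le C_1(K_0)$ once $T\le T(K)$. Take $K=2C_1(K_0)$. By continuity, this bound then holds up to a time depending only on $K_0$.

### Differences

Let $u,\tilde u$ be solutions with $\mathcal M\le K$, and let $\Delta$ denote differences. Put
$$\mathsf d=\sup_{[0,T]}d^1(u,\tilde u),\qquad \mathsf d_0=d^1(u(0),\tilde u(0)),$$
$$\chi(x)=\min\Big(1,\Big|\int_0^x\Delta n(0,\cdot)\Big|\Big),\qquad \mathsf e=\sup_{[0,T]}\big\|\chi\,(|u'|+|n|+|Rn'|)\big\|.$$
Constants may now depend on $K$. Duhamel's formula gives $\|\Delta y\|\lesssim T^{1/2}\mathsf d$. Moreover $\|\Delta G\|\lesssim T\mathsf d$ and $\|\Delta G'\|+\|\Delta y'\|\lesssim\mathsf d$. Since $n-n(0)=2\operatorname{Re}(\bar u(0)y)+|y|^2$, we obtain
$$\|\Delta u\|_\infty+\|\Delta n\|+\|\Delta u'\|_{H^{-1}}+\|\Delta G\|_\infty\lesssim\mathsf d_0+T^{1/4}\mathsf d.$$
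Pointwise, $|\Delta A_\pm|\lesssim\chi+|\Delta G|$ and $|q_a|+|V_a'u+V_aq_a|\lesssim|u'|+|n|+|Rn'|$. So (3.2), (3.3) and (F3) give
$$\|\Delta Z_\pm\|\lesssim\mathsf d_0+\mathsf e+T^{3/4}\mathsf d.$$
Apply (3.4) with $\tilde A_\pm$ and $\psi=\Delta u'$, using
$$\tilde A_\pm\Delta u'=\Delta(A_\pm q_a)-(\Delta A_\pm)q_a-\tfrac{ia}2\tilde A_\pm\Delta(nu).$$
This gives $\mathsf d\lesssim\mathsf d_0+\mathsf e+T^{1/4}\mathsf d$. For $T\le T(K)$ we conclude that
$$\mathsf d\lesssim\mathsf d_0+\mathsf e\lesssim\mathsf d_0+\|\chi\|_\infty. \tag{3.5}$$

Uniqueness follows at once. If $\tilde u(0)\to u(0)$, then $\chi\to0$ boundedly and locally uniformly. The functions $|u'|+|n|+|Rn'|$, $t\in[0,T]$, form a compact set in $L^2$, so $\mathsf e\to0$. This proves continuous dependence.

### Existence

For data in $\mathcal Z^k_\rho$, $k\ge2$, apply (3.5) to $u$ and its translate by $\varepsilon$. Then $\mathsf d_0+\|\chi\|_\infty=O(\varepsilon)$, so $\|u''\|$ stays bounded. By (F1), the solution exists in $\mathcal Z^k_\rho$ for a time depending only on $\mathcal M(u_0)$.

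For $u_0\in\mathcal Z^1_\rho$, write $S_Mu_0=u_0+\phi_M'$ with $\phi_M\to0$ in $H^2$. Then
$$\int_0^x(n_{S_Mu_0}-n_{u_0})=2\operatorname{Re}\Big([\bar u_0\phi_M]_0^x-\int_0^x\bar u_0'\phi_M\Big)+\int_0^x|\phi_M'|^2\to0$$
uniformly in $x$. By (3.5), the solutions with data $S_Mu_0$ are Cauchy in $C([0,T];\mathcal Z^1_\rho)$. Their limit is a solution.

### Global bounds

Let $\beta>-|\alpha|$. It suffices to bound $\mathcal M(u(t))$ for smooth solutions in terms of $t$ and $\mathcal M(u_0)$.

If $\alpha=0$, then $\beta>0$ and $R\ge0$, so the conservation law bounds $\|u'\|$. If $\alpha\ne0$, then (2.3) with $\lambda=|\alpha|$ gives
$$E\ge\min(1,1+\beta/|\alpha|)\big(\|q_\alpha\|^2+\tfrac{\alpha^2}4Q\big).$$
Since $J=2\operatorname{Im}(\bar uq_\alpha)+\alpha\rho^2n$ and $\langle Rn',n\rangle=0$, (F1) gives
$$\frac{dE}{dt}=2\beta\operatorname{Im}\int(Rn')\bar uq_\alpha .$$
Now $\|uRn'\|^2\le\rho^2\|Rn'\|^2+\|n\|_3\|Rn'\|_3^2\lesssim Q$. Hence $|dE/dt|\lesssim E$, and $\|u'\|$ is bounded on bounded time intervals.

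In both cases, (3.1) and the Gagliardo–Nirenberg inequality give
$$\frac d{dt}\|n\|^2\lesssim\|u\|_\infty^2\|u'\|^2,\qquad \|u\|_\infty^2\lesssim\rho^2+(\|n\|\|u'\|)^{2/3}.$$
Gronwall's inequality completes the proof of Theorem B. ∎

## 4. A critical a priori estimate

From now on $\alpha=\beta=1$. In this section $u$ is a solution with data in $\mathcal Z_\rho^\infty$, $\rho\geq0$. It is global and smooth by Theorem B.

### The Lax pair

Put $W=Rn$ and define the operators
$$L=L_u=D+u\Pi\bar u,\qquad P=-i\partial_x^2+2u\Pi\partial_x\bar u+iW.$$
With $\ell=\ell(u)$, we have
$$[x,P]=-2L,\qquad L_t=[P,L]+W',\qquad \ell_t=P\ell+W'u. \tag{4.1}$$
The first identity follows from $[x,\Pi\partial_x]=-\Pi$. For the other two, let $p=\Pi n$, so that $u_t=-iu''+2up'+iWu$. With $\mathsf A=u\Pi\bar u$ and $\mathsf B=u\Pi\partial_x\bar u$, the second follows from
$$[\partial_x^2,\mathsf A]=u''\Pi\bar u-u\Pi\bar u''+2[\partial_x,\mathsf B],\qquad [\mathsf B,\mathsf A]=u\Pi n'\Pi\bar u=u(p'\Pi+\Pi\bar p')\bar u .$$
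For the third, expansion using (3.1) gives
$$\ell_t-P\ell-W'u=u\,\big(p^2+\Pi(n^2)-2\Pi(np)\big)',$$
which vanishes because $n=p+\bar p$.

The operator $P$ is skew-symmetric, $[\partial_x^k,P]$ has order $k$, and $[x,P]$ has order one. Energy estimates for the regularization $S_MPS_M$ therefore produce a unitary propagator $U(t)$, with $U_t=PU$ and $U(0)=1$. Both $U$ and $U^*$ preserve $H^\infty$ and $\Sigma=\{\psi:\psi,x\psi\in H^\infty\}$.

To any $r\in H^\infty$ we associate
$$f=u-r,\qquad h=\bar uf-\rho^2,\qquad g=Df+u\Pi h=\ell(u)-Lr. \tag{4.2}$$
If $r(t)=U(t)r(0)$, then $\|r\|$ is constant and
$$f_t=-if''+2u\Pi h'+iWf,\qquad g_t=Pg+W'f. \tag{4.3}$$

### The decomposition lemma

An *$(\eta,N)$-decomposition* of $u$ is a splitting $u=v+w$ with
$$v\in\mathcal Z^1_\rho,\qquad \|\ell(v)\|\le N,\qquad \|w\|\le\eta,\qquad N\ge N_0.$$
The next lemma converts such a splitting into bounds on $(r,g)$, and back.

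**Lemma 2.** *There is an absolute $\eta_0>0$ such that the following hold for $\eta\le\eta_0$ and $u\in\mathcal Z_\rho^\infty$.*

(a) *Given an $(\eta,N)$-decomposition with $w\in H^\infty$, there is $r\in H^\infty$ with $\|r\|\le2\eta$ and $\|g\|\lesssim N$. For fixed $N$, if a sequence of such pairs $(v,w)$ converges in $\mathcal Z^1_\rho\times L^2$, then $f$ converges in $L^\infty$ and $r,g,h$ converge in $L^2$.*

(b) *If $r\in H^\infty$ and $\|r\|\le\eta$, then $u$ has a $(2\eta,N_*)$-decomposition with $N_*=\max(N_0,2\|g\|)$. Moreover $\|f\|_\infty+\|h-n_v\|\lesssim N_*^{1/2}$.*

*Proof.* Whenever $u=v+w$ and $f=v+\sigma$, we have
$$k:=h-n_v=\bar w(v+\sigma)+\bar v\sigma,\qquad g=\ell(v)+D\sigma+w\Pi n_v+v\Pi k+w\Pi k. \tag{4.4}$$
We use Lemma 1(a) throughout. The operator $(D+iN)^{-1}$ maps $L^1\to L^\infty$ with norm at most $1$, and $L^1\to L^2$ with norm at most $N^{-1/2}$.

(a) Solve $\sigma=-(D+iN)^{-1}(w\Pi k)$ in the norm $\|\sigma\|_*=\|\sigma\|_\infty+N^{1/2}\|\sigma\|$. Since $\|k\|\lesssim\eta N^{1/2}+\|\sigma\|_*$, this affine map is a contraction with constant $O(\eta)$. Its fixed point satisfies $\|\sigma\|_*\lesssim\eta^2N^{1/2}$, and bootstrapping gives $\sigma\in H^\infty$. Set $r=w-\sigma$. By (4.4),
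$$g=\ell(v)-iN\sigma+w\Pi n_v+v\Pi k,$$
so $\|g\|\lesssim N$. The fixed point and these formulas depend continuously on $(v,w)\in\mathcal Z^1_\rho\times L^2$.

(b) Suppose $u$ has a $(2\eta,N)$-decomposition with $N\ge N_*$. This is true for large $N$, with $w=0$. Then $\sigma=w-r\in H^1$, $\|\sigma\|\le3\eta$, and $\|k\|\lesssim\eta(N^{1/2}+\|\sigma\|_\infty)$. Solving (4.4) for $D\sigma$ gives
$$\|\sigma\|_\infty^2\le2\int|\sigma\sigma'|\lesssim\eta(N+N^{1/2}\|k\|)+\eta\|\sigma\|_\infty\|k\|\lesssim\eta(N+\|\sigma\|_\infty^2).$$
Hence $\|f\|_\infty\lesssim N^{1/2}$ and $\|k\|\lesssim\eta N^{1/2}$.

Put $e=(D+iN)^{-1}(w\Pi k)\in H^1$ and $v_1=f+e$. Then $\|e\|\lesssim\eta^2$, and
$$\|u-v_1\|\le2\eta,\qquad \|v_1-v\|\lesssim\eta,\qquad \|v_1\|_\infty\lesssim N^{1/2}.$$
Furthermore,
$$\ell(v_1)=g+(v_1-u)\Pi n_v+v_1\Pi(n_{v_1}-n_v)-v\Pi k-iNe.$$
Every term after $g$ has norm $O(\eta N)$. Thus $\|\ell(v_1)\|\le N/2+C\eta N\le3N/4$.

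We may therefore replace $N$ by $\max(N_*,3N/4)$ without changing $\eta$. After finitely many steps $N=N_*$, and the bounds on $f$ and $k$ hold at that level. ∎

**Proposition 3.** *Suppose $u(0)$ has an $(\eta,N)$-decomposition with $\eta\le\eta_0/2$ and $w\in H^\infty$. Take $r(0)$ from Lemma 2(a), and let $r(t)=U(t)r(0)$. Then*
$$\|g(t)\|+\|f(t)\|_\infty^2+\rho\|h(t)\|\le Ce^{C|t|}N,$$
*and $u(t)$ has a $(4\eta,Ce^{C|t|}N)$-decomposition. Here $C$ depends only on $\delta$. If $\delta=\infty$, the exponential can be omitted.*

*Proof.* At each time, Lemma 2(b) gives a $(4\eta,N_*)$-decomposition with $N_*=\max(N_0,2\|g(t)\|)$. Since $n=n_v+2\operatorname{Re}(\bar vw)+|w|^2$, Young's inequality gives
$$\|W'\|_3+\|W'\|_\infty\lesssim N_*^{2/3},\qquad \rho\|W'\|\lesssim N_*.$$
Consequently
$$\|W'f\|\le\big(\rho^2\|W'\|^2+\|n_v\|_3\|W'\|_3^2\big)^{1/2}+\|W'\|_\infty\|w-r\|\lesssim N_*.$$
By (4.3), $\|g(t)\|\le\|g(0)\|+\int_0^t\|W'f\|\,d\tau$. Apply Gronwall's inequality and Lemma 2(b). If $\delta=\infty$, then $W=0$. ∎

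Define the frequency tail $\omega_M(u)=\|\max(M,|D|)^{-1}u'\|$.

**Corollary 4.** *Let $\mathcal A\subset\mathcal Z^\infty_\rho$. Suppose that $\mathcal M(S_1u_0)+\omega_1(u_0)$ is bounded on $\mathcal A$, and that $\sup_{\mathcal A}\omega_M\to0$ as $M\to\infty$. Then for all large $M$ and all $u_0\in\mathcal A$,*
$$\omega_M(u(t))\lesssim_{\mathcal A}e^{C|t|}\big(\omega_M(u_0)+M^{-1}\big). \tag{4.5}$$
*In particular, for $\rho=0$, bounded $L^2$-equicontinuous subsets of $H^\infty$ stay equicontinuous on bounded time intervals.*

*Proof.* Take $v=S_Mu_0$ and $w=u_0-v$. Then $\|w\|\le\omega_M(u_0)$ and $\|v'\|\le2M\omega_M(u_0)$. The function $y=v-S_1u_0$ is bounded in $L^2$, so $Q\lesssim1+\|y\|_6^6\lesssim1+\|v'\|^2$. Hence
$$\|\ell(v)\|\lesssim\|v'\|+Q^{1/2}\lesssim1+M\omega_M(u_0).$$
Apply Proposition 3, and at time $t$ use $\omega_M(v+w)\le M^{-1}\|v'\|+\|w\|$. ∎

## 5. Convergence at each time

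**Proposition 5.** *If smooth data $u_j(0)$ converge in $\mathcal X^0$, then $u_j(t)$ converges in $\mathcal X^0$ for every $t$.*

We first prove convergence up to a constant phase (Steps 1–3), and then determine the phase (Step 4).

Fix $T>0$ and work on $[0,T]$. Apply Lemma 2(a) with $v=S_Mu_j(0)$ and fixed large $M,N$. Then $f_j(0)$ converges in $L^\infty$, and $r_j(0),g_j(0),h_j(0)$ converge in $L^2$. Proposition 3 gives two uniform facts.

**(U1)** The norms $\|f_j\|_\infty$, $\|r_j\|$, $\|g_j\|$, $\|h_j\|$ and $\|W_j\|_{H^3}$ are bounded. For $W_j$ we use $n=h+\bar fr+|r|^2$. When $\rho=0$, we use $u_j(t)=U_j(t)u_j(0)$ and $\|h\|\le\|u\|\|f\|_\infty$.

**(U2)** For every $\varepsilon>0$, we can write $u_j(t)=v+w$ with $\|w\|\le\varepsilon$ and $\|v\|_\infty\le C_\varepsilon$.

We often use dominated convergence in the following form. If $a_j$ is bounded in $L^\infty$ and converges in $L^2_{\rm loc}$, and $\psi_j$ converges in $L^2$, then $a_j\psi_j$ converges in $L^2$.

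### Resolvent estimates

Let $|\operatorname{Im}z|=\kappa$, $\mathcal R_0=(D-z)^{-1}$ and $u=v+w$. Put
$$\epsilon=\|w\|+\kappa^{-1/2}\|v\|_\infty,\qquad \|\varphi\|_{(\kappa)}=\|\varphi\|+\kappa^{-1/2}\|\varphi\|_\infty.$$
The explicit kernel of $\mathcal R_0$ gives
$$\|\mathcal R_0\psi\|_{(\kappa)}\le2\kappa^{-1}\|\psi\|,\qquad \|\mathcal R_0(u\psi)\|_{(\kappa)}\le2\epsilon\kappa^{-1/2}\|\psi\|.$$
Also $\|\bar u\varphi\|\le\epsilon\kappa^{1/2}\|\varphi\|_{(\kappa)}$. Thus $\mathcal R_0u\Pi\bar u$ has norm at most $2\epsilon^2$ with respect to $\|\cdot\|_{(\kappa)}$. For $\epsilon\le1/2$,
$$(L_u-z)^{-1}=(1+\mathcal R_0u\Pi\bar u)^{-1}\mathcal R_0,\qquad \kappa\|(L_u-z)^{-1}-\mathcal R_0\|\le8\epsilon^2. \tag{5.1}$$
In this range the resolvent is Lipschitz in $u\in L^2+L^\infty$, uniformly in $\operatorname{Re}z$. By (U2), we can make $\epsilon\to0$ as $\kappa\to\infty$, uniformly over all $u_j(t)$.

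For $t>0$ the same conclusions apply to $Y_j(t)=x-2tL_j(0)$, with $x-2tD$ in place of $D$, because
$$x-2tL_u=-2t\,e^{ix^2/4t}L_{\tilde u}\,e^{-ix^2/4t},\qquad \tilde u=e^{-ix^2/4t}u.$$

We also need an algebraic identity. Let $Y_1,Y_2,B$ be self-adjoint with $B$ bounded. Put $\mathcal R_i=(Y_i+B-z)^{-1}$ and $C_0=B+z_0-z$, where $z,z_0$ are non-real. Then
$$\mathcal R_1-\mathcal R_2=(1-\mathcal R_1C_0)\big[(Y_1-z_0)^{-1}-(Y_2-z_0)^{-1}\big](1-C_0\mathcal R_2). \tag{5.2}$$

### Step 1. The position operators converge

Let $X_j=U_j^*xU_j$ and $\Lambda_j=U_j^*L_jU_j$. By (4.1), on $\Sigma$ we have $\partial_tX_j=-2\Lambda_j$ and $\partial_t\Lambda_j=W_j'(t,X_j)$. Since $\Sigma$ is a core for all these operators,
$$\Lambda_j(t)=L_j(0)+\int_0^tW_j'(\tau,X_j(\tau))\,d\tau,\qquad X_j(t)=Y_j(t)+B_j(t), \tag{5.3}$$
where $B_j(t)=-2\int_0^t(t-\tau)W_j'(\tau,X_j(\tau))\,d\tau$ is uniformly bounded. Set
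$$b(t)=\limsup_{j,l\to\infty}\|B_j-B_l\|,\qquad \mu(t)=\limsup_{j,l\to\infty}\|W_j'-W_l'\|_\infty.$$
We show that $b=\mu=0$.

Fix $t$ and $\operatorname{Im}z>0$. Apply (5.2) with $\operatorname{Re}z_0=\operatorname{Re}z$ and $\operatorname{Im}z_0$ large. The resolvents of $Y_j+B_j$ and $Y_l+B_j$ then differ by $o(1)$, uniformly in $\operatorname{Re}z$. Hence
$$\limsup_{j,l}\sup_{\operatorname{Re}z}\|(X_j-z)^{-1}-(X_l-z)^{-1}\|\lesssim b. \tag{5.4}$$
By Stone–Weierstrass, $\varphi(Y_j+B_j)-\varphi(Y_l+B_j)\to0$ in norm for each $\varphi\in C_0(\mathbb R)$. Also $\|e^{i\lambda(Y_l+B_j)}-e^{i\lambda X_l}\|\le|\lambda|\|B_j-B_l\|$. Fourier inversion therefore gives
$$\limsup_{j,l}\|\varphi(X_j)-\varphi(X_l)\|\lesssim\|\varphi\|_{H^2}\,b.$$
Take $\varphi=W'_{j_0}(t)$ and let $j_0\to\infty$. With the reverse Fatou lemma, this gives
$$\limsup_{j,l}\|W_j'(X_j)-W_l'(X_l)\|\lesssim b+\mu,\qquad b(t)\lesssim\int_0^t(b+\mu)\,d\tau. \tag{5.5}$$

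To bound $\mu$, we recover the density from $X$. Drop the index $j$. For $\psi\in\Sigma$ and $k=\bar u\,U\psi$, (4.3) gives
$$\frac d{dt}\int(U\psi)\bar f=2\int(\Pi k')(\rho^2+\bar h)+2\int k\,\overline{\Pi h'}=0.$$
Here $\Pi k'$ is integrable because $x\Pi k'=\Pi(xk)'-\Pi k\in L^2$, and its integral is zero. Define
$$\zeta^f=U^*\frac{f(t)}{x-z},\qquad \zeta^u=U^*\frac{u(t)}{x-z},\qquad \zeta^0=\frac{f(0)}{x-z}.$$
The conservation law says that $\langle(X-\bar z)\psi,\zeta^f\rangle=\langle(x-\bar z)\psi,\zeta^0\rangle$. Since $x=X+2tL(0)-B$ on $\Sigma$ and $(X-\bar z)\Sigma$ is dense,
$$\zeta^f=\zeta^0+(X-z)^{-1}(2tL(0)-B)\zeta^0,\qquad \zeta^u=\zeta^f+(X-z)^{-1}r(0). \tag{5.6}$$
Let $h_+(z)$ denote the holomorphic extension of $h_+$. Then $\Pi\frac{\rho^2+h}{x-z}=\frac{h_+-h_+(z)}{x-z}$, so
$$L(0)\zeta^0=\Big(\frac{g-h_+(z)u}{x-z}+\frac{if}{(x-z)^2}\Big)\Big|_{t=0}.$$
Thus $\zeta_j^0$ and $L_j(0)\zeta_j^0$ are bounded and Cauchy in $L^2$, uniformly in $\operatorname{Re}z$. By (5.4) and (5.6),
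$$\limsup_{j,l}\sup_{\operatorname{Re}z}\big(\|\zeta^f_j-\zeta^f_l\|+\|\zeta^u_j-\zeta^u_l\|\big)\lesssim b.$$

If $\delta<\infty$, take $\operatorname{Im}z=\delta$. The Poisson formula gives
$$\|\zeta^u\|^2=\tfrac\pi\delta\big(\rho^2+e^{-\delta|D|}n\big)(\operatorname{Re}z).$$
By (2.1), $W'$ is the convolution of $e^{-\delta|D|}n$ with a Schwartz function. Hence $\mu\lesssim b$, and (5.5) with Gronwall's inequality gives $b=\mu=0$. If $\delta=\infty$, this is trivial.

We conclude that for each $t$ the resolvents of $X_j$ converge in norm. By (5.2), (5.3) and (5.5), so do those of $\Lambda_j$. The vectors $\zeta^f_j,\zeta^u_j$ at $z=i$ converge in $L^2$.

### Step 2. The propagators converge up to phase

Fix $t$ and let $\chi_\kappa(\lambda)=\lambda/(\lambda+i\kappa)$. By (5.1) and (5.3), as $\kappa\to\infty$,
$$\chi_\kappa(x)U_j=U_j\chi_\kappa(x-2tD)+o(1),\qquad \chi_\kappa(D)U_j=U_j\chi_\kappa(D)+o(1)$$
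in norm, uniformly in $j$. So for each $\psi\in L^2$ the set $\{U_j\psi\}$ is tight in space and frequency, hence precompact. The same holds for $\{U_j^*\psi\}$, because the pair $(x-2tD,D)$ is unitarily equivalent to $(x,D)$.

Every subsequence therefore has a further subsequence along which $U_j$ converges strongly to a unitary $U$. Along it, $u_j=(x-i)U_j\zeta^u_j$ converges in $L^2_{\rm loc}$ to some $u$, and $(L_j+i\kappa)^{-1}$ converges strongly to some $\mathcal R$.

Let $(U,u,\mathcal R)$ and $(\tilde U,\tilde u,\tilde{\mathcal R})$ be two such limits. By Step 1, $\tilde UU^*$ commutes with $(x\pm i)^{-1}$. It is therefore multiplication by a unimodular function $\Omega$. Step 1 also gives $\tilde u=\Omega u$ and $\tilde{\mathcal R}\Omega=\Omega\mathcal R$.

We claim that $\Omega$ is constant. Fix $x_0$ and a large $\kappa$. Set
$$\varphi_0=e^{-\kappa^2(x-x_0)^2},\qquad \psi=(D+i\kappa)\varphi_0,\qquad \varphi_j=(L_j+i\kappa)^{-1}\psi.$$
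By (5.1), $\|\varphi_j-\varphi_0\|_\infty\le1/4$ and $\bar u_j\varphi_j$ is bounded in $L^2$. So $\bar u_j\varphi_j\rightharpoonup\bar u\varphi$, where $\varphi=\mathcal R\psi$. Pass to the limit in the equation for $\varphi_j$, and do the same along the second subsequence with right side $\Omega\psi$. This gives
$$(D+i\kappa)\varphi+u\Pi(\bar u\varphi)=\psi,\qquad (D+i\kappa)(\Omega\varphi)+\Omega u\Pi(\bar u\varphi)=\Omega\psi.$$
Thus $\varphi,\Omega\varphi\in W^{1,1}_{\rm loc}$ and $(\Omega\varphi)'=\Omega\varphi'$. Since $|\varphi|\ge1/2$ near $x_0$, we get $\Omega'=0$ there. This proves the claim.

All subsequential limits thus differ by constant phases. So there are unimodular numbers $c_j=c_j(t)$ such that $c_jU_j(t)$ converges strongly to a unitary. In particular,
$$c_jr_j\ \text{converges in }L^2,\qquad c_jf_j\ \text{converges in }L^2_{\rm loc}. \tag{5.7}$$

### A flux identity

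Suppose $\psi_t=-i\psi''+2u\Pi k'+iW\psi+\Xi$, where $k=\bar u\psi-\text{const}\in H^\infty$. Using (4.3), $\overline{Df}=\bar g-\bar u\,\overline{h_+}$ and $u\bar f=\rho^2+\bar h$, we find
$$\partial_t(\bar f\psi)=\partial_x\big[D(\bar f\psi)+2\bar g\psi+2\rho^2k_++\Gamma(h,k)\big]+\bar f\,\Xi, \tag{5.8}$$
where
$$\Gamma(h,k)=2\partial_x^{-1}\big(\overline{h_-}\,k_+'-\overline{h_+}\,k_-'\big).$$
In each product the two frequencies have the same sign. The output frequency therefore dominates that of $k$, and Cauchy–Schwarz gives $|\widehat\Gamma(\xi)|\lesssim\langle\xi\rangle\|h\|\|k\|_{H^{-1}}$. Hence
$$\|\Gamma(h,k)\|_{H^{-2}}\lesssim\|h\|\|k\|_{H^{-1}}. \tag{5.9}$$
For $h,k\in H^\infty$ we have $\Gamma\in L^2$. The identity applies to $\psi=u$ and $\psi=f$ with $\Xi=0$, and to $\psi=g$ with $\Xi=W'f$.

### Step 3. Strong convergence up to phase

We establish the following property, with $\rho_*>0$ and $m_j=|f_j|^2-\rho_*^2$.

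**(C)** For each $t$, the functions $c_jg_j$, $h_j$, $m_j$ converge in $L^2$, and $n_j$, $\bar u_jg_j$ converge in $L^1+L^2$. All these norms, and $\|f_j\|_\infty$, are bounded on $[0,T]$. Also $c_jf_j$ converges in $L^2_{\rm loc}$, and $f_j(0)$ converges in $L^\infty$.

**The case $\rho>0$.** Take $\rho_*=\rho$. By (4.3),
$$\gamma_j(t):=U_j^*g_j(t)=g_j(0)+\int_0^tU_j^*(W_j'f_j)\,d\tau. \tag{5.10}$$
Let $\nu(t)=\limsup_{j,l}\|\gamma_j-\gamma_l\|$. Fix $t$ and temporarily absorb $c_j$ into $U_j,u_j,f_j,r_j,g_j$. This does not change $h_j$, $\gamma_j$ or the integrand in (5.10).

By (5.7), (4.2) and (U1), $h_j$ and $g_j$ converge weakly in $L^2$, say to $h$ and $g$. Since $U_j$ converges strongly to a unitary, $\limsup\|g_j-g\|\le\nu$. Put
$$e_j=(D+i)^{-1}(r_j\Pi h_j),\qquad v_j=f_j+e_j.$$
The operator $(D+i)^{-1}r$ has Hilbert–Schmidt norm at most $\|r\|$. So $e_j$ converges in $L^2$, and it is bounded in $L^\infty$. We have
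$$\begin{aligned}
n_{v_j}-h_j&=2\operatorname{Re}(\bar f_je_j)+|e_j|^2-\bar r_jf_j,\\
Dv_j&=g_j-f_j\Pi h_j-ie_j,\\
\ell(v_j)-g_j&=f_j\Pi(n_{v_j}-h_j)+e_j\Pi n_{v_j}-ie_j.
\end{aligned} \tag{5.11}$$
The first line converges in $L^2$. The first two lines bound $\mathcal M(v_j)$, so $v_j$ converges locally uniformly and $\Pi n_{v_j}$ converges weakly in $H^1$. Hence the third line converges in $L^2$. Lemma 1(b) now gives
$$\limsup\|h_j-h\|\lesssim\nu.$$

Next, $n_j-h_j=\bar f_jr_j+|r_j|^2$ converges in $L^1+L^2$. Let $W'$ be the weak limit of $W_j'$. Then $\limsup\|W_j'-W'\|\lesssim\nu$, and therefore $\limsup\|W_j'f_j-W'f\|\lesssim\nu$.

By (5.10) and the reverse Fatou lemma, $\nu(t)\lesssim\int_0^t\nu$. Thus $\nu=0$. Since $m_j=h_j-\bar r_jf_j$, property (C) follows.

**The case $\rho=0$.** Here $c_ju_j(t)=c_jU_j(t)u_j(0)$ already converges in $L^2$. To detect the phase, we replace $f_j$ by a solution of the same linear equation that tends to $\rho_*=1$ at infinity.

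Drop the index. Let $f=1+\sigma$, where, for a fixed large $\kappa$,
$$\sigma(0)=-(L+i\kappa)^{-1}\big(u\,\Pi(\bar u)\big)\big|_{t=0},\qquad \sigma_t=P\sigma+2u\,\Pi(\bar u')+iW.$$
Then $\sigma(t)\in H^\infty$. Set $h=\bar uf$ and $g=Df+u\Pi h$. Since $u\in H^\infty$, the computation of $L_t$ is valid on $1+H^\infty$. So (4.3), (5.6), (5.8) and (5.10) hold for the new $f,g,h$; in (5.6) we use only the first formula. By the resolvent estimates, $\sigma_j(0)$ converges in $L^2\cap L^\infty$. Also $g_j(0)=-i\kappa\sigma_j(0)$.

Conservation of mass gives $\|h\|+\|W'f\|\lesssim\|f\|_\infty$. The real part of (5.8) with $\psi=f$ is
$$m_t=\partial_x\operatorname{Re}\big(2\bar gf+\Gamma(h,h)\big), \tag{5.12}$$
so $\|m_t\|_{H^{-3}}\lesssim\|g\|^2+\|f\|_\infty^2$.

By (U2), there is a uniform length $a\in(0,1]$ such that every interval $I$ of that length satisfies
$$\int_I|f'|\le\|g\|+\|u\|_{L^2(I)}\|h\|\le\|g\|+\tfrac14\|f\|_\infty.$$
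Hence $|f|\ge\frac12\|f\|_\infty-\|g\|$ on some such interval. Testing $m$ against a bump supported there gives
$$\|f\|_\infty^2\lesssim1+\|g\|^2+\|m\|_{H^{-3}}.$$
Gronwall's inequality now bounds the right side uniformly on $[0,T]$.

By (5.6), $c_jf_j$ converges in $L^2_{\rm loc}$. Hence $h_j$ converges in $L^2$. Since $n_j$ converges in $L^1$, $W_j'$ converges in $L^2$, and (5.10) shows that $c_jg_j$ converges in $L^2$.

Finally, $m_j$ converges in $H^{-3}$ by (5.12). Its derivative $m_j'=-2\operatorname{Im}(\bar f_jg_j-\bar h_j\Pi h_j)$ converges in $L^1+L^2\subset H^{-1}$. Both convergences are bounded in $t$. So $m_j$ converges boundedly in $L^2$, and (C) holds.

### Step 4. The phase converges

In both cases,
$$-i\bar ff'=\bar fg-\rho^2h_+-\bar hh_+. \tag{5.13}$$
Apply (5.8) with $\psi=g$, and with $\psi=u$, for which $\bar fu=\rho^2+\bar h$. By (C) and (5.9), both fluxes converge in $H^{-2}$ at each time, boundedly in time. The source for $\psi=g$ is $\rho_*^2W'+W'm$, where $W_j$ converges in $L^2$ and $W_j'm_j$ converges in $L^1$. Integrating in time gives
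$$\big[\operatorname{Im}(\bar f_jf_j')\big]_0^t=\mathcal K_j'+\mathcal E_j, \tag{5.14}$$
where $\mathcal K_j\in L^2$ converges in $H^{-2}$ and $\mathcal E_j$ converges in $L^1$.

Consider the two times $0$ and $t$. By (5.13), $\bar f_jf_j'$ converges in $L^1+L^2$. Hence $m_j$ converges in $L^2\cap C_0$. There is therefore $x_1$ such that $|f_j|\ge\rho_*/2$ on $[x_1,\infty)$, for all $j$ and both times.

Since $f_j(t)-f_j(0)\in H^1$, the function $\theta_j=\arg(f_j(t)/f_j(0))$ has a branch in $H^1(x_1,\infty)$. We have
$$\rho_*^2(\arg f)'=\operatorname{Im}(\bar ff')-\frac m{|f|^2}\operatorname{Im}(\bar ff'),$$
and the last term converges in $L^1(x_1,\infty)$. Thus $\theta_j'$ converges in $L^1+L^2$, and (5.14) gives
$$\rho_*^2\theta_j(x)=\mathcal K_j(x)-\int_x^\infty\tilde{\mathcal E}_j,$$
with $\tilde{\mathcal E}_j$ convergent in $L^1(x_1,\infty)$. There is no constant of integration, because $\theta_j$ and $\mathcal K_j$ are square integrable.

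Let $\varphi\in C_c^\infty(-1,0)$ have integral $1$. The last formula shows that $\varphi*\theta_j$ converges uniformly on $[x_1,\infty)$. Convergence of $\theta_j'$ shows the same for $\theta_j-\varphi*\theta_j$. Hence $f_j(t)$ converges uniformly on $[x_1,\infty)$, and likewise on a left half-line.

Since $c_jf_j(t)$ converges locally and $|f_j|\ge\rho_*/2$ there, $c_j$ converges. For $\rho=0$ this proves Proposition 5.

For $\rho>0$, we now know that $r_j,g_j,h_j$ converge in $L^2$. So $f_j'$ converges in $L^1+L^2$, and $f_j$ converges uniformly on $\mathbb R$. Also $e_j$ converges in $L^2\cap L^\infty$. By (5.11), $v_j$ converges in $\mathcal Z_\rho^1$, while $u_j-v_j=r_j-e_j$ converges in $L^2$. This proves Proposition 5. ∎

## 6. Proof of Theorem A

For $u_0\in\mathcal X^0$, choose smooth $u_j(0)\to u_0$ and define $\Phi_tu_0=\lim u_j(t)$. Interlacing two sequences shows that the limit does not depend on this choice. A diagonal argument shows that each $\Phi_t$ is continuous.

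The curves $t\mapsto u_j(t)\in\mathcal X^0$ are continuous and converge pointwise. For each $m\geq1$, the closed sets
$$\{t:\operatorname{dist}(u_j(t),u_l(t))\le1/m\ \text{ for all }j,l\ge j_0\},\qquad j_0\in\mathbb N,$$
cover $\mathbb R$. By Baire's theorem, the union of their interiors is dense, and some $t_0$ belongs to this union for every $m$. Then $u_j(\tau_j)\to\Phi_{t_0}u_0$ whenever $\tau_j\to t_0$. For any $t_j\to t$, it follows that
$$u_j(t_j)=\Phi_{t-t_0}\,u_j(t_j-t+t_0)\to\Phi_{t-t_0}\Phi_{t_0}u_0=\Phi_tu_0.$$
Hence $u_j$ converges in $C([-T,T];\mathcal X^0)$ for every $T$.

Now let $0<s<1$, and suppose that $u_j(0)$ converges in $\mathcal X^s$. Summation over dyadic $M$ gives
$$\sum_{M\ge M_1}M^{2s}\omega_M(u)^2\simeq\|\max(M_1,|D|)^{s-1}u'\|^2.$$
For $u=u_j(0)$, this tends to zero as $M_1\to\infty$, uniformly in $j$. By (4.5), the same holds for $u_j(t)$, uniformly in $j$ and $|t|\le T$. The high frequencies are thus uniformly small in $H^s$, so $u_j$ converges in $C([-T,T];\mathcal X^s)$.

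For every $0\le s<1$, the solution map therefore sends convergent sequences of smooth data to convergent sequences of solutions. Smooth data are dense, so the map has a unique continuous extension. ∎
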